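\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem*{maina}{Theorem A}
\newtheorem*{mainb}{Theorem B}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\Gen}{\mathsf{Gen}}
\newcommand{\List}{\mathsf{List}}

\title[Up to the boundary of Shearer's region]{Approximating the independence polynomial up to the boundary of Shearer's region}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Shearer's region of a graph describes both the optimal form of the Lov\'asz local lemma and the zero-free polydisks of the independence polynomial. Harvey, Srivastava and Vondr\'ak approximated this polynomial at relative distance $\alpha$ from the boundary of the region, in time exponential in $\alpha^{-1/2}$, and left open whether polynomial dependence on $1/\alpha$ is possible. We give a randomized algorithm that achieves this on all graphs, with no bound on the degrees. The boundary itself can also be located in polynomial time. As a consequence, the independence polynomial of bounded degree graphs can be approximated efficiently at the negative critical point, which completes the classification of real activities. The proof turns the tree recursion for ratios into a sampler, and shows that one short list of samples determines the ratios of all induced subgraphs.
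\end{abstract}

\maketitle

\section{Introduction and main result}
The \emph{independence polynomial} of a graph $G=(V,E)$, in the variables $z=(z_v)\in\mathbb C^V$, is
\begin{equation}\label{eq:def}
Z_G(z):=\sum_{\substack{I\subseteq V\\ I\text{ independent}}}\ \prod_{v\in I}z_v .
\end{equation}
Physicists know it as the partition function of the hard-core gas with activities $z_v$. We write $n=|V|$. The \emph{Shearer region} of $G$ is
\[
\cS_G:=\{x\in[0,\infty)^V\mid Z_{G[S]}(-x)>0\text{ for all }S\subseteq V\}.
\]

Shearer~\cite{Sh} showed that $x\in\cS_G$ precisely when every family of events with dependency graph $G$ and probabilities at most $x_v$ can be avoided with positive probability. The best possible lower bound on this probability is then $Z_G(-x)$. Scott and Sokal~\cite{SS} showed that $x\in \cS_G$ is also equivalent to $Z_G$ having no zeros in the polydisk $\{z\mid |z_v|\le x_v\text{ for all }v\}$.

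Let us say that $x$ has \emph{slack} $\alpha$ if $(1+\alpha)x\in\cS_G$. A \emph{relative $\varepsilon$-approximation} to $Z\ne0$ is a number $e^wZ$ with $w\in\mathbb C$ and $|w|\le\varepsilon$. Harvey, Srivastava and Vondr\'ak~\cite{HSV} proved that if $G$ has maximum degree $\Delta$ and $x$ has slack $\alpha$, then such an approximation to $Z_G(z)$, for $z$ in the above polydisk, can be computed deterministically in time
\begin{equation}\label{eq:HSV}
\left(\frac{n}{\varepsilon\alpha}\right)^{O(\log\Delta/\sqrt\alpha)}.
\end{equation}
They also showed that the problem becomes \#P-hard when the slack may be exponentially small, and that the factor $1/\sqrt\alpha$ is inherent in the correlation decay method. Whether another method could have polynomial dependence on $1/\alpha$ was left open. In particular, the complexity at slack $1/\mathrm{poly}(n)$ was unknown, even for $\Delta=3$.

We settle this problem for randomized algorithms. All numerical inputs below are assumed to have rational real and imaginary parts, written in binary.

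\begin{maina}[inside the region]
Consider the following task. Given a graph $G$, numbers $\alpha,\varepsilon\in(0,1]$, a vector $x$ with slack $\alpha$, and $z\in\mathbb C^V$ with $|z_v|\le x_v$ for all $v$, output a relative $\varepsilon$-approximation to $Z_G(z)$ with probability at least $3/4$.
\begin{itemize}
\item[(i)] The task can be performed in time polynomial in the input size, $1/\alpha$ and $1/\varepsilon$.
\item[(ii)] Under the randomized exponential time hypothesis, there is a $\kappa>0$ such that it cannot be performed in time $\alpha^{-\kappa}$ times a polynomial in the input size, even for $z=-x$ and $\varepsilon=1/10$.
\end{itemize}
\end{maina}

The polynomial in (i) does not depend on the degrees of $G$. We have made no attempt to keep its exponent small.

Our second result needs no promise on the input. For nonzero $p\in[0,\infty)^V$ put
\[
\tau(p):=\sup\{t\ge0\mid tp\in\cS_G\}.
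\]
This is the smallest modulus of a zero of $t\mapsto Z_G(tp)$.

\begin{mainb}[locating the boundary]
There is a randomized algorithm which, given a graph $G$, a nonzero $p\in[0,\infty)^V$ and $\varepsilon\in(0,1]$, runs in time polynomial in the input size and $1/\varepsilon$, and with probability at least $3/4$ outputs a number $t$ with
\[
(1-\varepsilon)\tau(p)\le t<\tau(p).
\]
\end{mainb}

Taking $\varepsilon=\alpha/2$, one can distinguish $(1+\alpha)p\in\cS_G$ from $p\notin\cS_G$ in time polynomial in the input size and $1/\alpha$. The deterministic test in~\cite{HSV} takes time $(n/\alpha)^{O(\sqrt{n/\alpha}\log\Delta)}$.

For fixed slack and bounded degree, a polynomial time algorithm was found independently of~\cite{HSV} by Patel and Regts~\cite{PaR}, using Barvinok's interpolation method. Recently Yin and Zhang~\cite{YZ} obtained deterministic approximation schemes without a degree bound under high-temperature conditions.

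\subsection{Motivation}
Shearer's criterion consists of exponentially many inequalities, each with exponentially many terms, and in applications of the local lemma it is usually replaced by a weaker statement with a simpler hypothesis. Theorem B says that the optimal criterion can be checked efficiently, up to any inverse polynomial margin.

A second motivation is the complexity of $Z_G$ at a uniform real activity $\lambda$, on graphs of maximum degree at most $d+1$, where $d\ge2$. Put
\[
\lambda^*(d):=\frac{d^d}{(d+1)^{d+1}},\qquad \lambda_c(d):=\frac{d^d}{(d-1)^{d+1}}.
\]
There are efficient approximation algorithms for $-\lambda^*<\lambda<\lambda_c$ \cite{We,HSV,PaR}. Approximation is NP-hard for $\lambda>\lambda_c$ \cite{SlS,GSV} and for $\lambda<-\lambda^*$ \cite{GGS,BGGS}. A randomized algorithm at $\lambda_c$ follows from the work of Chen, Chen, Yin and Zhang~\cite{CCYZ}. To our knowledge $-\lambda^*$ was the only real activity left. It is covered by the following consequence of Theorem A.

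\begin{corollary}\label{cor:critical}
Let $d\ge2$. For graphs of maximum degree at most $d+1$ and complex activities with $|z_v|\le\lambda^*(d)$, a relative $\varepsilon$-approximation to $Z_G(z)$ can be computed in randomized time polynomial in the input size and $1/\varepsilon$.
\end{corollary}

Theorem B applies to two further classical quantities.

\begin{corollary}\label{cor:growth}
The growth rate of a free partially commutative monoid, given by its commutation graph, and the largest root of the matching polynomial of a graph with at least one edge, both admit fully polynomial randomized approximation schemes.
\end{corollary}

Theorem A(i) also extends to soft repulsive interactions, such as those of the anti-ferromagnetic Ising model; see Corollary~\ref{cor:soft}. Our algorithms depend on randomness, and we do not answer the following.

\begin{question}
Is there a deterministic algorithm with the guarantees of Theorem A(i), at least for graphs of bounded degree?
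\end{question}

\subsection{Approach}
Our use of ratios resembles the method that Peters and Regts~\cite{PR} use for the zeros of the Ising model; see also~\cite{PR19}. They replace the partition function by ratios, which obey a recursion on Weitz's tree of self-avoiding walks~\cite{We}. They then trap the ratios in a forward invariant set that avoids one forbidden value. In the ferromagnetic case the zero-free arc ends at a parameter where the recursion has a parabolic fixed point.

Near such a parameter the recursion barely contracts, so truncating the tree is expensive. This is the source of the exponent in~\eqref{eq:HSV}. The invariant set does survive at the parabolic parameter, and we show that for the independence polynomial at negative activities this is enough for an algorithm.

To this end we read the recursion as a branching process, whose branching probabilities are the ratios and whose output is a heap of pieces in the sense of Cartier--Foata~\cite{CF} and Viennot~\cite{Vi}. Given exact ratios this is a Boltzmann sampler~\cite{DFLS}; recursive samplers of this kind for heaps are due to Abbes and Jug\'e~\cite{AJ}. The obstacle is that the process may ask for the ratio of any of the $2^n$ induced subgraphs. We observe that a random heap for $G$ contains a random heap for every induced subgraph. A polynomial number of stored samples therefore answers all these queries at once, and can drive the sampler at slightly larger activities. A rejection step, as in~\cite{JVV}, keeps errors from accumulating.

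Learning a sampler's parameters along an annealing schedule is familiar from the algorithm for the permanent~\cite{JSV}. Stored samples are used to answer exponentially many queries in the algorithm for counting words accepted by an automaton~\cite{ACJR}.

\subsubsection{Organization}
Section~\ref{sec:ratios} treats the ratios and their invariant domains. Section~\ref{sec:heaps} relates them to heaps, and Section~\ref{sec:learn} contains the sampling algorithm. The main results are deduced in Section~\ref{sec:proofs}.

\section{Ratios}\label{sec:ratios}
Fix a graph $G$ on $V=\{1,\ldots,n\}$ and write $\cS=\cS_G$. Let $N(v)$ be the set of neighbors of $v$, let $N[v]=N(v)\cup\{v\}$, and abbreviate $S\setminus\{v\}$ to $S-v$. For $S\subseteq V$ and $y\in\mathbb C^V$ put $q_S(y):=Z_{G[S]}(-y)$, so that $q_\emptyset=1$. For $v\in S$ we have $q_S=q_{S-v}-y_vq_{S\setminus N[v]}$. Whenever $q_{S-v}(y)\ne0$ we define
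\begin{equation}\label{eq:ratio}
R_{S,v}(y):=\frac{y_v\,q_{S\setminus N[v]}(y)}{q_{S-v}(y)},\qquad\text{so that}\qquad q_S=(1-R_{S,v})\,q_{S-v}.
\end{equation}
With this choice of sign the forbidden value of the ratio is $1$. Writing $V_i=\{i,\ldots,n\}$, we obtain
\begin{equation}\label{eq:product}
q_V=\prod_{i=1}^n(1-R_{V_i,i}).
\end{equation}
At a point of $\cS$ all ratios lie in $[0,1)$, and hence
\begin{equation}\label{eq:monotone}
0<q_T\le q_S\le1\qquad\text{on $\cS$, whenever }S\subseteq T.
\end{equation}

\subsection{Invariant disks}
For $v\in S$ and $u\in N(v)\cap S$, let $S_u$ be obtained from $S$ by removing $v$ and all neighbors of $v$ that are smaller than $u$. The next identity is one step of Weitz's recursion.

\begin{lemma}\label{lem:recursion}
If $q_T(y)\ne0$ for all proper subsets $T$ of $S$, then for $v\in S$,
\[
R_{S,v}(y)=y_v\prod_{u\in N(v)\cap S}\frac1{1-R_{S_u,u}(y)}.
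\]
\end{lemma}
\begin{proof}
By~\eqref{eq:ratio} the factor indexed by $u$ is $q_{S_u-u}/q_{S_u}$. The product of these factors telescopes to $q_{S\setminus N[v]}/q_{S-v}$.
\end{proof}

The following two lemmas are known~\cite{Sh,SS}. We include the short proofs.

\begin{lemma}\label{lem:disks}
Let $x\in\cS$ and $|y_u|\le x_u$ for all $u$. Then for all $v\in S\subseteq V$,
\[
q_S(y)\ne0\qquad\text{and}\qquad |R_{S,v}(y)|\le R_{S,v}(x)<1 .
\]
Moreover, on $|t|\le1$ the function $t\mapsto R_{S,v}(tx)$ is given by a power series with nonnegative coefficients and no constant term.
\end{lemma}
\begin{proof}
Use induction on $|S|$. If $|R|\le\rho<1$, then $|1-R|^{-1}\le(1-\rho)^{-1}$. So Lemma~\ref{lem:recursion} gives the bound on the ratio, and then~\eqref{eq:ratio} gives $q_S(y)\ne0$. The rational function $R_{S,v}(tx)$ thus has no poles in $|t|\le1$. The claim about its coefficients follows by expanding each factor in Lemma~\ref{lem:recursion} as a geometric series.
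\end{proof}

In particular, if $x\in\cS$ and $0\le y\le x$ coordinatewise, then $y\in\cS$, since no $q_S$ vanishes on the segment from $0$ to $y$.

\begin{lemma}\label{lem:path}
A path in $[0,\infty)^V$ that starts at $0$, and on which $q_V$ does not vanish, stays in $\cS$.
\end{lemma}
\begin{proof}
The set $\cS$ is relatively open and contains $0$. At a first point of the path outside $\cS$ we would have $q_S\ge q_V>0$ for all $S$, by~\eqref{eq:monotone} and continuity. This is a contradiction.
\end{proof}

Let $p\in[0,\infty)^V$ be nonzero and let $\tau=\tau(p)$. It follows that $\{t\ge0\mid tp\in\cS\}=[0,\tau)$, that $q_V(\tau p)=0$, and that $q_V(tp)\ne0$ for complex $t$ with $|t|<\tau$. Considering singletons shows that $\tau\le1/\max_vp_v$.

\subsection{Slack and the distance to the forbidden value}
We need a quantitative form of the observation that zeros occur only when a ratio equals $1$. Part (iii) below is a version of the automatic slack found by Harvey and Vondr\'ak~\cite{HV}.

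\begin{lemma}\label{lem:slack}
Let $p\in[0,\infty)^V$ be nonzero and let $\tau=\tau(p)$.
\begin{itemize}
\item[(i)] For $v\in S\subseteq V$ and $0\le s\le t<\tau$,
\[
0\le R_{S,v}(tp)-R_{S,v}(sp)\le\frac{t-s}{\tau-s}\,\bigl(1-R_{S,v}(sp)\bigr).
\]
In particular $R_{S,v}(tp)\le t/\tau$.
\item[(ii)] We have $\tau\ge1/\sum_vp_v$.
\item[(iii)] If $p\in\cS$, $\eta>0$ and $R_{V,v}(p)\le1-\eta$ for all $v$, then $p$ has slack $\eta/n$.
\end{itemize}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:disks}, the function $t\mapsto R_{S,v}(tp)$ is nondecreasing, convex and less than $1$ on $[0,\tau)$, and it vanishes at $0$. This gives (i).

Let $\varphi(t)=q_V(tp)$. As $\partial q_S/\partial y_v=-q_{S\setminus N[v]}$ for $v\in S$, we have
\[
\varphi'(t)=-\sum_vp_v\,q_{V\setminus N[v]}(tp),\qquad
\varphi''(t)=\sum_v\sum_{u\notin N[v]}p_up_v\,q_{V\setminus(N[u]\cup N[v])}(tp).
\]
So $\varphi$ is convex on $[0,\tau]$, and $0=\varphi(\tau)\ge\varphi(t)+(\tau-t)\varphi'(t)$ for $0\le t<\tau$. Taking $t=0$ gives (ii). Under the hypotheses of (iii),
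\[
-\frac{\varphi'(1)}{\varphi(1)}=\sum_v\frac{R_{V,v}(p)}{1-R_{V,v}(p)}<\frac n\eta ,
\]
and taking $t=1$ gives $\tau>1+\eta/n$.
\end{proof}

\subsection{The parabolic parameter}
Let $d\ge2$. On the rooted $d$-ary tree with $y_v=\lambda^*(d)$ for all $v$, the recursion is the iteration of
\[
f(R)=\frac{\lambda^*(d)}{(1-R)^d}.
\]
The point $R^*=1/(d+1)$ is fixed by $f$, and $f'(R^*)=dR^*/(1-R^*)=1$. Thus $f$ is not a strict contraction near $R^*$. However, the interval $[0,R^*]$ is forward invariant and far from $1$.

\begin{prop}\label{prop:parabolic}
Let $G$ have maximum degree at most $d+1$, and let $0\le x_v\le\lambda^*(d)$ for all $v$. Then $x\in\cS$, all ratios $R_{S,v}(x)$ are at most $1/d$, and $x$ has slack $1/(2n)$.
\end{prop}
\begin{proof}
We prove by induction on $|S|$ that $q_S(x)>0$, that $R_{S,v}(x)\in[0,1/d]$, and that $R_{S,v}(x)\le R^*$ if $v$ has at most $d$ neighbors in $S$. In Lemma~\ref{lem:recursion} each $u$ has at most $d$ neighbors in $S_u$, because $v$ has been removed. Hence, if $v$ has $k$ neighbors in $S$,
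\[
0\le R_{S,v}(x)\le\lambda^*(d)(1-R^*)^{-k}.
\]
The right-hand side is at most $R^*$ for $k\le d$, and equals $1/d$ for $k=d+1$. Now~\eqref{eq:ratio} gives $q_S(x)>0$. The statement about slack is trivial for $x=0$, and otherwise follows from Lemma~\ref{lem:slack}(iii) with $\eta=1/2$.
\end{proof}

\section{Heaps}\label{sec:heaps}
A \emph{heap} is a finite word over the alphabet $V$, considered up to interchanging consecutive letters that are distinct and non-adjacent in $G$. Heaps are multiplied by concatenation, and $\emptyset$ denotes the empty heap. For $h=w_1\cdots w_k$ we write $|h|=k$ and $y^h=y_{w_1}\cdots y_{w_k}$.

The positions $1,\ldots,k$ are the \emph{pieces} of $h$, and piece $i$ has \emph{label} $w_i$. They are partially ordered by the transitive closure of the relation that puts $i$ below $j$ when $i<j$ and $w_j\in N[w_i]$. Pieces with the same label form a chain, and if one piece covers another then their labels are equal or adjacent.

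We use two standard facts~\cite{Vi}. Two words represent the same heap if and only if their labelled posets are isomorphic. The factorizations $h=h'h''$ correspond bijectively to the down-sets of the poset of $h$, with $h'$ the down-set and $h''$ its complement.

\subsection{The recursion as a decomposition}
For $A\subseteq S\subseteq V$, let $\cH(S,A)$ be the set of heaps in which all labels lie in $S$ and all maximal pieces have labels in $A$. Thus $\cH(S,\emptyset)$ contains only the empty heap, and $\cH(S):=\cH(S,S)$ consists of all heaps with labels in $S$. For $v\in S$ define the set of \emph{pyramids}
\[
\cP(S,v):=\{h_1v\mid h_1\in\cH(S-v,N(v)\cap S)\}.
\]
These are the heaps in $\cH(S)$ that have exactly one piece labelled $v$, with every other piece below it.

\begin{lemma}\label{lem:decompose}
Let $v\in A\subseteq S$.
\begin{itemize}
\item[(i)] The heaps in $\cH(S,A)$ without a piece labelled $v$ are those in $\cH(S-v,A-v)$.
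\item[(ii)] The map $(\gamma,h_2)\mapsto\gamma h_2$ is a bijection from $\cP(S,v)\times\cH(S,A)$ onto the set of the other heaps in $\cH(S,A)$.
\end{itemize}
\end{lemma}
\begin{proof}
Part (i) is immediate. A maximal piece of $\gamma h_2$ is either maximal in $h_2$ or the top piece of $\gamma$, so $\gamma h_2\in\cH(S,A)$. The factor $\gamma$ is the down-set generated by the lowest piece labelled $v$, so the map is injective. Conversely, if $h\in\cH(S,A)$ has a piece labelled $v$, then the down-set generated by the lowest one belongs to $\cP(S,v)$. Every maximal piece of its complement is maximal in $h$, so the complement belongs to $\cH(S,A)$.
\end{proof}

We call $\gamma$ the \emph{first $v$-pyramid} of $\gamma h_2$. The decomposition yields the classical generating functions of~\cite{CF,Vi}.

\begin{lemma}\label{lem:series}
Let $x\in\cS$ and $|y_u|\le x_u$ for all $u$. For $A\subseteq S$ and $v\in S$,
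\[
\sum_{h\in\cH(S,A)}y^h=\frac{q_{S\setminus A}(y)}{q_S(y)},\qquad \sum_{\gamma\in\cP(S,v)}y^\gamma=R_{S,v}(y),
\]
and both series converge absolutely.
\end{lemma}
\begin{proof}
Use induction on $|S|$. The second identity for $S$ follows from the first one for $S-v$, and the sum of the absolute values of its terms is at most $R_{S,v}(x)<1$. The first identity is trivial if $A=\emptyset$. Otherwise take $v\in A$. By Lemma~\ref{lem:decompose}, each heap in $\cH(S,A)$ is uniquely a product of some number of elements of $\cP(S,v)$, followed by an element of $\cH(S-v,A-v)$. The series therefore converges absolutely to $(1-R_{S,v})^{-1}q_{S\setminus A}/q_{S-v}=q_{S\setminus A}/q_S$.
\end{proof}

\subsection{One heap for all induced subgraphs}
For $x\in\cS$, Lemma~\ref{lem:series} shows that
\[
\mu_x(h):=q_V(x)\,x^h
\]
is a probability distribution on $\cH(V)$. Given a heap $h$ and a set $S\subseteq V$, let $h_S\in\cH(S)$ be obtained from $h$ by deleting every piece whose label is outside $S$, together with every piece below such a piece.

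\begin{prop}\label{prop:projection}
Let $x\in\cS$, let $h$ have distribution $\mu_x$, and let $v\in S\subseteq V$. For each $\gamma\in\cP(S,v)$, the probability that $h_S$ has first $v$-pyramid $\gamma$ equals $x^\gamma$. In particular,
\begin{equation}\label{eq:projection}
\Pr(h_S\text{ has a piece labelled }v)=R_{S,v}(x).
\end{equation}
\end{prop}
\begin{proof}
The deleted pieces form a down-set $h'\in\cH(V,V\setminus S)$, and $h=h'h_S$. Conversely, suppose that $h=h'h''$ with $h'\in\cH(V,V\setminus S)$ and $h''\in\cH(S)$. Then $h'$ contains all pieces with labels outside $S$ and is generated by them as a down-set, so $h''=h_S$.

By Lemma~\ref{lem:decompose}, the event in question therefore consists of the products $h'\gamma h_2$ with $h'\in\cH(V,V\setminus S)$ and $h_2\in\cH(S)$, and these products are distinct. By Lemma~\ref{lem:series} its probability is
\[
q_V(x)\cdot\frac{q_S(x)}{q_V(x)}\cdot x^\gamma\cdot\frac1{q_S(x)}=x^\gamma .
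\]
Summing over $\gamma$ gives~\eqref{eq:projection}.
\end{proof}

\begin{remark}
At positive activities one passes from $G$ to $G[S]$ by conditioning on an event that is usually exponentially unlikely. There is no conditioning in~\eqref{eq:projection}: every ratio is the probability of an easily tested event under the single distribution $\mu_x$.
\end{remark}

\section{Learning the ratios}\label{sec:learn}
Fix an integer $L\ge\max\{100,n\}$, and set
\[
\ell=4L^2,\qquad\delta=L^{-5},\qquad m=L^{12},\qquad K=4L^7.
\]
These will be the largest allowed size of a heap, the accuracy of the ratios, the number of stored heaps, and the number of stages. We call a vector \emph{safe} if it has slack $1/L$.

The algorithms below toss at most $L^{25}$ coins, each with a rational bias. To work with fair bits, round each bias to $L^2$ binary digits. This changes the probability of any event by at most $L^{25}2^{-L^2}<1/100$, and our estimates leave room for this loss.

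\begin{lemma}\label{lem:tail}
If $x$ is safe, then $1-R_{S,v}(x)\ge1/(2L)$ for all $v\in S\subseteq V$, and $\mu_x(|h|>\ell)\le2^{-L}$.
\end{lemma}
\begin{proof}
We may assume $x\ne0$. Since $\tau(x)>1+1/L$, Lemma~\ref{lem:slack}(i) gives $R_{S,v}(x)\le L/(L+1)$, which implies the first claim. With $s=1$ and $t=1+1/(2L)$ it gives $1-R_{S,v}(tx)\ge(1-R_{S,v}(x))/2$. Thus $q_V(tx)\ge2^{-n}q_V(x)$ by~\eqref{eq:product}. As $t^{2L}\ge2$, we obtain
\[
\mu_x(|h|>\ell)\le t^{-\ell}\sum_h\mu_x(h)t^{|h|}=t^{-\ell}\frac{q_V(x)}{q_V(tx)}\le2^{n-2L}\le2^{-L}.\qedhere
\]
\end{proof}

\subsection{From ratios to samples}
A \emph{guide} is a function $r$ that assigns a number $r(S,v)\in[0,1]$ to each pair $v\in S\subseteq V$. For $A\subseteq S$ we define a recursive random procedure $\Gen_r(S,A)$. If $A=\emptyset$, it returns the empty heap. Otherwise it puts $v=\min A$ and tosses a coin with success probability $r(S,v)$.
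\begin{itemize}
\item On failure, it returns $\Gen_r(S-v,A-v)$.
\item On success, it independently computes $h_1=\Gen_r(S-v,N(v)\cap S)$ and $h_2=\Gen_r(S,A)$, and returns $h_1vh_2$.
\end{itemize}

By Lemma~\ref{lem:decompose} and induction on $|h|+|S|$, each $h\in\cH(S,A)$ is returned by exactly one sequence of outcomes. This sequence, and the pairs $(S,v)$ at which the tosses take place, do not depend on $r$. The sequence has $|h|$ successes. Let $P_r(h)$ be the probability that $\Gen_r(V,V)$ returns $h$. Then
\begin{equation}\label{eq:likelihood}
P_r(h)=\prod_{\text{successes}}r(S,v)\prod_{\text{failures}}\bigl(1-r(S,v)\bigr).
\end{equation}

Consider the sum of $|A|$ over the calls that are waiting to be executed. It starts at $n$, drops by one at each failure, and grows by at most $n$ at each success. Hence
\begin{equation}\label{eq:failures}
\text{a partial run of $\Gen_r(V,V)$ with $k$ successes has at most $n(k+1)$ failures.}
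\end{equation}

\begin{lemma}\label{lem:exact}
If $x\in\cS$ and $r(S,v)=R_{S,v}(x)$ for all pairs, then $P_r=\mu_x$.
\end{lemma}
\begin{proof}
We show by induction on $|h|+|S|$ that $\Gen_r(S,A)$ returns $h\in\cH(S,A)$ with probability $x^hq_S/q_{S\setminus A}$. This is clear for $A=\emptyset$. Otherwise let $v=\min A$. If $h$ has no piece labelled $v$, the probability is $(1-R_{S,v})x^hq_{S-v}/q_{S\setminus A}$. If $h=h_1vh_2$ as in Lemma~\ref{lem:decompose}(ii), it is
\[
R_{S,v}\cdot\frac{x^{h_1}q_{S-v}}{q_{S\setminus N[v]}}\cdot\frac{x^{h_2}q_S}{q_{S\setminus A}}.
\]
By~\eqref{eq:ratio}, both expressions have the required value.
\end{proof}

We will only know the ratios approximately. Call a guide \emph{good for $x$} if
\[
R_{S,v}(x)\le r(S,v)\le R_{S,v}(x)+\delta\qquad\text{for all }v\in S\subseteq V.
\]
A \emph{trial} for $x$ and $r$ runs $\Gen_r(V,V)$, and rejects as soon as there are more than $\ell$ successes. If a heap $h$ is returned, the trial accepts it with probability
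\begin{equation}\label{eq:accept}
\min\left\{1,\ \frac{x^hP_r(\emptyset)}{2P_r(h)}\right\}.
\end{equation}
Here $P_r(h)$ is recorded during the run, and $P_r(\emptyset)=\prod_i(1-r(V_i,i))$. By~\eqref{eq:failures}, a trial takes $O(L^3)$ tosses and evaluations of $r$, whether or not $r$ is good.

The procedure $\List(x,r)$ performs $10m$ independent trials and outputs the first $m$ accepted heaps. If fewer are accepted, it completes the list with empty heaps.

\begin{prop}\label{prop:list}
Let $x$ be safe and let $r$ be good for $x$. Let $\nu_x$ be $\mu_x$ conditioned on $|h|\le\ell$. Then the output of $\List(x,r)$ can be coupled with $m$ independent samples from $\nu_x$ so that the two agree with probability at least $1-e^{-m/5}$.
\end{prop}
\begin{proof}
Let $|h|\le\ell$. We compare the product~\eqref{eq:likelihood} with the same product for the exact ratios, which is $\mu_x(h)$ by Lemma~\ref{lem:exact}. Each success factor is at least its exact counterpart. By Lemma~\ref{lem:tail}, each failure factor is at least $1-2L\delta$ times its exact counterpart. There are at most $n(\ell+1)\le5L^3$ failures, so
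\[
P_r(h)\ge(1-10L^4\delta)\,\mu_x(h)\ge\tfrac12\mu_x(h).
\]
Taking $h=\emptyset$, and using $r\ge R$ for the upper bound, we get $\frac12q_V(x)\le P_r(\emptyset)\le q_V(x)$. It follows that $x^hP_r(\emptyset)\le\mu_x(h)\le2P_r(h)$. Hence the minimum in~\eqref{eq:accept} is attained by its second term.

A trial therefore accepts a given $h$ with $|h|\le\ell$ with probability exactly $x^hP_r(\emptyset)/2$. This is proportional to $\mu_x(h)$, so an accepted heap has distribution $\nu_x$. The total probability of acceptance is at least $\frac14(1-2^{-L})\ge\frac15$.

In an infinite sequence of trials, the accepted heaps are independent with distribution $\nu_x$. By Hoeffding's inequality, the probability that fewer than $m$ of the first $10m$ trials accept is at most $e^{-m/5}$.
\end{proof}

The distribution $\nu_x$ does not depend on the guide. This is why the error of one stage will not be passed on to the next.

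\subsection{From samples to ratios}
Let $p\in[0,\infty)^V$ be nonzero and rational. Put $t_j=j/K$ and $x^{(j)}=t_jp$ for $0\le j\le K$. Start with $\widehat R_0=0$, and for $j=1,\ldots,K$ do the following.
\begin{enumerate}
\item Define the guide $r_j=\min\{1,\widehat R_{j-1}+3\delta/4\}$.
\item Compute and store $\List(x^{(j)},r_j)$.
\item Define $\widehat R_j(S,v)$ to be the fraction of heaps $h$ in this list for which $h_S$ has a piece labelled $v$.
\end{enumerate}

The function $\widehat R_j$ is not tabulated. Each value is computed when needed from the $j$th list alone, which consists of $m$ words of length at most $\ell$. Every value of a guide is a multiple of $1/(4m)$. The whole procedure therefore runs in time polynomial in $L$ and the size of $p$.

\begin{prop}\label{prop:learn}
Suppose that $\tau(p)\ge1/L$. With probability at least $9/10$, the following hold for every $j\in\{1,\ldots,K\}$ such that $x^{(j)}$ is safe:
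\begin{itemize}
\item[(i)] the guide $r_j$ is good for $x^{(j)}$;
\item[(ii)] $|\widehat R_j(S,v)-R_{S,v}(x^{(j)})|\le\delta/4$ for all $v\in S\subseteq V$.
\end{itemize}
\end{prop}
\begin{proof}
The indices of the safe vectors form an initial segment, and (ii) is true for $j=0$. Let $x^{(j)}$ be safe. Condition on any outcome of the earlier stages for which (ii) holds at $j-1$.

Writing $\tau=\tau(p)$, we have $\tau-t_{j-1}>\tau/(L+1)\ge1/(2L^2)$. So by Lemma~\ref{lem:slack}(i),
\[
0\le R_{S,v}(x^{(j)})-R_{S,v}(x^{(j-1)})\le\frac{2L^2}K=\frac\delta2.
\]
On the other hand, $\widehat R_{j-1}(S,v)+3\delta/4$ exceeds $R_{S,v}(x^{(j-1)})$ by at least $\delta/2$ and at most $\delta$. This proves (i).

We may now apply Proposition~\ref{prop:list}. Fix a pair $(S,v)$. By~\eqref{eq:projection} and Lemma~\ref{lem:tail}, the probability under $\nu_{x^{(j)}}$ that $h_S$ has a piece labelled $v$ differs from $R_{S,v}(x^{(j)})$ by at most $2^{-L}\le\delta/8$. By Hoeffding's inequality, the frequency of this event in $m$ independent samples differs from its expectation by more than $\delta/8$ with probability at most
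\[
2e^{-m\delta^2/32}=2e^{-L^2/32}\le2e^{-3L}.
\]
There are at most $L2^L$ pairs. Hence (ii) fails at $j$ with conditional probability at most $e^{-m/5}+2L2^Le^{-3L}\le e^{-L}$. Summing over the stages finishes the proof, as $Ke^{-L}<1/10$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}
\subsection{Proof of Theorem A}
\subsubsection{Proof of part (i)}
Vertices with $x_v=0$ can be deleted without changing $Z_G(z)$, so we assume that $V$ is nonempty and that all $x_v$ are positive. Let
\[
L=\max\{100,n,\lceil1/\alpha\rceil,\lceil1/\varepsilon\rceil\},
\]
and run the procedure of Proposition~\ref{prop:learn} with $p=x$. We have $\tau(p)>1$, and $x^{(K)}=x$ is safe. Thus $r_K$ is good for $x$ with probability at least $9/10$. Condition on such a guide, and compute a new list $\List(x,r_K)$.

Put $y=-z$. For a heap $h$ and $i\in V$, define $X_i(h)=y^\gamma/x^\gamma$ if $h_{V_i}$ has first $i$-pyramid $\gamma$, and $X_i(h)=0$ if $h_{V_i}$ has no piece labelled $i$. Then $|X_i|\le1$. By Proposition~\ref{prop:projection} and Lemma~\ref{lem:series},
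\[
\mathbb E_{\mu_x}X_i=\sum_{\gamma\in\cP(V_i,i)}y^\gamma=R_{V_i,i}(y).
\]
Let $Y_i$ be the average of $X_i$ over the list. The algorithm outputs $\prod_{i=1}^n(1-Y_i)$, which is computed exactly in polynomial time.

Replacing $\mu_x$ by $\nu_x$ changes the expectation of $X_i$ by at most $2^{1-L}\le\delta/4$. For $m$ independent samples from $\nu_x$, the real part of the average deviates from its expectation by more than $\delta/4$ with probability at most $2e^{-m\delta^2/32}$. The same holds for the imaginary part. So, outside an event of probability at most $e^{-m/5}+4Le^{-3L}<1/10$,
\[
|Y_i-R_{V_i,i}(y)|\le\delta\qquad\text{for all }i.
\]

By Lemmas~\ref{lem:disks} and~\ref{lem:tail}, the complex ratios stay away from the forbidden value: $|1-R_{V_i,i}(y)|\ge1/(2L)$. Consequently $1-Y_i=(1-R_{V_i,i}(y))(1+\theta_i)$ with $|\theta_i|\le2L\delta\le1/2$. By~\eqref{eq:product}, the output equals $e^wZ_G(z)$, where
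\[
|w|\le\sum_i|\log(1+\theta_i)|\le4L^2\delta\le\varepsilon.
\]
The probability of failure, including the rounding of the coins, is less than $1/4$. \qed

\subsubsection{Proof of part (ii)}
The hypothesis states that, for some $c>0$, no bounded-error randomized algorithm solves 3-SAT with $n$ variables in time $O(2^{cn})$. By the reductions of~\cite{IPZ,JS} it implies the same statement, with another constant $c>0$, for computing the independence number of an $n$-vertex graph of maximum degree at most $3$. Let $G$ be such a graph, and suppose that the task can be performed in time $\alpha^{-\kappa}$ times a polynomial.

Fix $j\in\{0,\ldots,n\}$, let $x_v=j/(8n)$ for all $v$, and put $Q=q_V(x)$. Since $1/8<\lambda^*(2)=4/27$, Proposition~\ref{prop:parabolic} and~\eqref{eq:product} give $x\in\cS_G$ and $2^{-n}\le Q\le1$. Form $G'$ by adding a vertex adjacent to all others. Extend $x$ to $x'$ by giving this vertex a value $s\in[0,Q)$.

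A set consisting of the new vertex and $S\subseteq V$ has polynomial $q_S(x)-s\ge Q-s>0$. Hence $x'\in\cS_{G'}$ and $Z_{G'}(-x')=Q-s$. By~\eqref{eq:ratio} and~\eqref{eq:monotone}, every ratio of $G'$ at $x'$ is at most $1-(Q-s)$. Lemma~\ref{lem:slack}(iii) shows that $x'$ has slack $(Q-s)/(n+1)$.

Start from $s=0$. In each round, approximate $Q-s$ with $\varepsilon=1/10$, and add half the real part of the answer to $s$, rounding to $30n$ binary digits. Repetition and taking medians make the probability of a wrong answer in any round negligible. As long as $Q-s\ge2^{-25n}$, a round multiplies $Q-s$ by a factor in $[1/3,2/3]$. During $15n$ rounds we thus have $Q-s\ge2^{-n}3^{-15n}\ge2^{-25n}$, so all calls can use $\alpha=2^{-25n}/(n+1)$. At the end, $0<Q-s\le(2/3)^{15n}<300^{-n}$.

In this way we find the values of the univariate polynomial $Z_G(-t)$ at $t=j/(8n)$, for $j=0,\ldots,n$, with errors less than $300^{-n}$. The absolute values of all coefficients of all Lagrange basis polynomials for these nodes sum to at most
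\[
\sum_{j=0}^n\frac{2^n(8n)^n}{j!\,(n-j)!}=\frac{(32n)^n}{n!}<100^n .
\]
Interpolating and rounding therefore recovers the integer coefficients of $Z_G$. Its degree is the independence number of $G$. The total time is $2^{25\kappa n}\mathrm{poly}(n)$, which contradicts the hypothesis if $\kappa<c/25$. \qed

\subsection{Proof of Theorem B}
After rescaling we may assume that $\max_vp_v=1$. Then $\tau=\tau(p)$ lies in $[1/n,1]$, by Lemma~\ref{lem:slack}(ii). Let $L=\max\{100,\lceil20n/\varepsilon\rceil\}$ and run the procedure of Proposition~\ref{prop:learn}. Output $t_j$ for the first $j$ such that
\begin{equation}\label{eq:stop}
\max_{v\in V}\widehat R_j(V,v)>1-\varepsilon/2 ,
\end{equation}
and output $0$ if there is none. We show that the output is correct whenever the conclusions of the proposition hold.

Suppose that $x^{(j)}$ is safe and that~\eqref{eq:stop} fails at $j$. Then $R_{V,v}(x^{(j)})\le1-\varepsilon/4$ for all $v$. By Lemma~\ref{lem:slack}(iii), or trivially if $j=0$, we have $(1+\varepsilon/(4n))t_j<\tau$. Hence
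\[
\tau-t_j>\frac{\varepsilon\tau}{5n}\ge\frac{4\tau}L .
\]
Since $1/K\le\tau/L$, it follows that $t_{j+1}<(1-3/L)\tau$. So $x^{(j+1)}$ is safe as well.

Now $x^{(0)}$ is safe, while $x^{(K)}=p$ is not. Therefore~\eqref{eq:stop} holds for some $j$, and for the first such $j$ the vector $x^{(j)}$ is safe. In particular $t_j<\tau$. Finally, Lemma~\ref{lem:slack}(i) gives
\[
t_j/\tau\ge\max_vR_{V,v}(x^{(j)})>1-\varepsilon/2-\delta/4\ge1-\varepsilon .
\]
This proves the theorem. \qed

\subsection{Consequences}
\begin{proof}[Proof of Corollary~\ref{cor:critical}]
By Proposition~\ref{prop:parabolic}, Theorem A(i) applies with $x_v=\lambda^*(d)$ for all $v$ and $\alpha=1/(2n)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:growth}]
Let $G$ be the complement of the commutation graph, so that the monoid is $\cH(V)$, and let $p$ be the all-ones vector. By Lemma~\ref{lem:series} the growth series is $1/q_V(tp)$. Its radius of convergence is $\tau(p)$, so the growth rate is $1/\tau(p)$.

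Next let $G$ be the line graph of a graph $H$ with $k$ vertices, and again let $p$ be the all-ones vector. The matching polynomial of $H$ is $s^kZ_G(-s^{-2}p)$, so its largest root is $\tau(p)^{-1/2}$. In both cases Theorem B applies.
\end{proof}

We end with soft interactions, in the setting of~\cite{SS}. Given a number $W_{uv}\in[0,1]$ for each unordered pair of distinct vertices, put
\[
Z^W(z):=\sum_{U\subseteq V}\ \prod_{u\in U}z_u\prod_{\{u,v\}\subseteq U}W_{uv}.
\]
The anti-ferromagnetic Ising model of~\cite{PR}, with field $\xi$ and weight $b>1$ for each cut edge, is obtained by taking $z_u=\xi b^{\deg u}$, with $W_{uv}=b^{-2}$ on edges and $W_{uv}=1$ elsewhere.

\begin{corollary}\label{cor:soft}
Let $\alpha,\varepsilon,\omega\in(0,1]$ and $x\in[0,\infty)^V$, and let all $W_{uv}$ lie in $\{0\}\cup[\omega,1]$. Suppose that $Z^W$ has no zeros in the closed polydisk around $0$ with radii $(1+\alpha)x_v$. Then, for $|z_v|\le x_v$, a relative $\varepsilon$-approximation to $Z^W(z)$ can be computed in randomized time polynomial in the input size, $1/\alpha$, $1/\varepsilon$ and $1/\omega$.
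\end{corollary}
\begin{proof}
We build a graph $G'$ on a set $V'\supseteq V$. Join $u$ and $v$ by an edge if $W_{uv}=0$. If $0<W_{uv}<1$, add a new vertex $a=a_{uv}$ adjacent to $u$ and $v$ only. For $y\in\mathbb C^V$ define $y'\in\mathbb C^{V'}$ by
\[
y'_u=y_u\prod_{v:\,W_{uv}>0}W_{uv}\quad(u\in V),\qquad y'_{a_{uv}}=1-W_{uv}.
\]
In $q_{V'}(y')$, summing over the state of $a_{uv}$ gives a factor $W_{uv}$ if neither $u$ nor $v$ is occupied, and a factor $1$ otherwise. Together with the factors in $y'_u$ and $y'_v$, the pair contributes $W_{uv}^2$ if both are occupied, and $W_{uv}$ otherwise. Thus $q_{V'}(y')=c\,Z^W(-y)$, where $c$ is the product of the positive $W_{uv}$.

Starting at $0$, first raise the coordinates $a_{uv}$ to $1-W_{uv}$, and then raise $y$ from $0$ to $(1+\alpha)x$. The polynomial $q_{V'}$ does not vanish along this path. By Lemma~\ref{lem:path} its endpoint lies in $\cS_{G'}$, and so does every smaller nonnegative vector.

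For $v\in V$ the ratio $R_{S,v}$ is proportional to the $v$th coordinate. We can multiply this coordinate of $x'$ by $1+\alpha$ without leaving $\cS_{G'}$, so $1-R_{S,v}(x')\ge\alpha/2$. For $a=a_{uv}$, evaluating at $x'$ and using~\eqref{eq:monotone}, we get
\[
1-R_{V',a}=\frac{q_{V'}}{q_{V'-a}}\ge\frac{q_{V'}}{q_{V'\setminus\{a,u,v\}}}=W_{uv}\,\frac{q_{V'}}{q_{V'\setminus\{u,v\}}}\ge\frac{\omega\alpha^2}4 .
\]
By Lemma~\ref{lem:slack}(iii), $x'$ has slack $\omega\alpha^2/(4|V'|)$. It remains to apply Theorem A(i) to $G'$ at the activities $-y'$, where $y=-z$.
\end{proof}

\end{document}
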